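\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\Db}{|D|^{\beta/2}}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\sR}{\mathsf R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\fin}{f_{\rm in}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\begin{document}

\title{The log-log law for $L^2$-critical fractional Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fractional NLS, log-log law, exponential asymptotics, half-wave equation}
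\subjclass[2020]{35Q55, 35B44, 35R11}

\begin{abstract}
We study negative energy solutions of $iu_t-|D|^\beta u+|u|^{2\beta}u=0$ on the line. For $\beta$ close to $2$ and mass slightly above that of the ground state $Q$, we determine the exact blow-up speed:
\[
\|\Db u(t)\|_{L^2}^2\sim \|\Db Q\|_{L^2}^2\,\frac{\log|\log(T-t)|}{2\pi(T-t)} .
\]
We also show that the singularity absorbs exactly the mass of $Q$. The main point is a two-sided estimate for the exponentially small radiation of the self-similar profile. In the whole range $1\le\beta<2$, we prove without any spectral input that even solutions with negative energy and less than twice the mass of $Q$ blow up in finite time.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}
Let $1\le\beta<2$ and let $|D|^\beta$ be the Fourier multiplier with symbol $|\xi|^\beta$. We study
\begin{equation}\label{CP}
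iu_t-|D|^\beta u+|u|^{2\beta}u=0,\qquad u(0)=u_0\in H^{\beta/2}(\R).
\end{equation}
There is a unique maximal solution $u\in C([0,T),H^{\beta/2})$, and if $T<\infty$ then $\|\Db u(t)\|_2\to\infty$ as $t\to T$; see \cite{HS,KLR}. The flow preserves
\[
M(u)=\int|u|^2,\qquad E(u)=\frac12\int|\Db u|^2-\frac{1}{2\beta+2}\int|u|^{2\beta+2},\qquad P(u)=\Im\int\bar uu_x,
\]
and the scaling $\lambda^{1/2}u(\lambda^\beta t,\lambda x)$ leaves both the equation and $M$ unchanged. The ground state $Q=Q_\beta$ is the positive even solution of $|D|^\beta Q+Q=Q^{2\beta+1}$ studied in \cite{FL}. The sharp Gagliardo--Nirenberg inequality reads
\begin{equation}\label{GN}
E(u)\ge\frac12\Big(1-\Big(\frac{M(u)}{M(Q)}\Big)^\beta\Big)\|\Db u\|_2^2 ,
\end{equation}
so negative energy requires $M(u)>M(Q)$.

\subsection{The local case}
For $\beta=2$, blow-up near $Q$ follows the log-log law. This was predicted in \cite{LPSS}, and the first solutions of this type are due to Perelman \cite{Per}. For negative energy and slightly supercritical mass, Merle and Rapha\"el proved the upper bound on the rate \cite{MR1,MR2}, the matching lower bound with its constant \cite{MR3}, and the quantization of the mass \cite{MR4}. Kwak and Kwon \cite{KK} recently obtained the lower bound for radial solutions of any mass.

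\subsection{Blow-up results in the nonlocal case}
For $\beta<2$ there is no pseudo-conformal symmetry, and the usual variance argument fails. Krieger, Lenzmann and Rapha\"el \cite{KLR} constructed minimal mass blow-up solutions for $\beta=1$. Lan \cite{Lan} proved that, for $\beta$ close to $2$, negative energy and slightly supercritical mass imply $T<\infty$ and
\begin{equation}\label{lan}
\|\Db u(t)\|_2^2\lesssim\frac{|\log(T-t)|^{1/8}}{T-t}.
\end{equation}
The log-log law, suggested by the computations of \cite{KSM}, was left open there, as was any nontrivial lower bound.

For $\beta=1$ and even data of negative energy and slightly supercritical mass, Park \cite{Park} proved blow-up using a computer-assisted spectral property. In the same setting Kim, Kwon and Park \cite{KKP} proved a log-log upper bound with an unspecified constant, by Borel summation of the profile. They expect their method to give such an upper bound in the setting of \cite{Lan} too. To our knowledge, no matching lower bound was known for any $\beta<2$.

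In dimensions $d\ge2$, Boulenger, Himmelsbach and Lenzmann \cite{BHL} showed that radial negative energy solutions blow up in finite or infinite time, and Nguyen and Dinh \cite{ND} excluded the second possibility. These proofs use radial Sobolev decay, which is not available on the line.

\subsection{Main results}

\begin{theorem}[The log-log law]\label{T1}
There is $\beta_0<2$ with the following property. For every $\beta\in(\beta_0,2)$ there is $\alpha_0>0$ such that, if
\begin{equation}\label{hyp}
u_0\in H^{\beta/2}(\R),\qquad E(u_0)<0,\qquad \|u_0\|_2<\|Q\|_2+\alpha_0,
\end{equation}
then $T<\infty$ and
\begin{equation}\label{law}
\lim_{t\to T}\frac{\|\Db u(t)\|_2}{\|\Db Q\|_2}\sqrt{\frac{T-t}{\log|\log(T-t)|}}=\frac1{\sqrt{2\pi}} .
\end{equation}
Moreover, there are parameters $\lambda(t),x(t),\gamma(t)$ and $u^*\in L^2$ such that, as $t\to T$, $x(t)$ converges and
\[
u(t)-\frac{e^{i\gamma(t)}}{\lambda(t)^{1/2}}Q\Big(\frac{\cdot-x(t)}{\lambda(t)}\Big)\to u^*\ \text{ in }L^2,\qquad
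\lambda(t)^\beta\sim\frac{2\pi(T-t)}{\log|\log(T-t)|}.
\]
We have $M(u^*)=M(u_0)-M(Q)$, and $u^*\notin H^\sigma$ for every $\sigma>0$.
\end{theorem}

\begin{theorem}[Blow-up in the whole range]\label{T2}
Let $1\le\beta<2$. If $u_0\in H^{\beta/2}(\R)$ is even, $E(u_0)<0$ and $M(u_0)<2M(Q)$, then $T<\infty$.
\end{theorem}

\begin{remark}
Theorem \ref{T1} replaces \eqref{lan} by an asymptotic equality under the same hypotheses, up to the values of $\beta_0$ and $\alpha_0$. No symmetry is assumed. The finiteness of $T$ in it is taken from \cite{Lan}. The constant $2\pi$ does not depend on $\beta$.
\end{remark}

\begin{remark}
For $\beta=1$, Theorem \ref{T2} extends the blow-up assertion of \cite{Park} to all masses below $2M(Q)$, with a proof that uses no computer.
\end{remark}

\begin{remark}
We do not prove \eqref{law} for all $1\le\beta<2$. Closeness to $2$ is used for the spectral property of \cite{Lan} and throughout Section \ref{S2}, above all to show that the radiation does not vanish. Theorem \ref{T2} gives no rate.
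\end{remark}

\subsection{Outline of the proof}
The dynamical scheme for Theorem \ref{T1} is that of Merle and Rapha\"el \cite{MR3}: a local virial estimate, a mass flux, and a Lyapunov functional that combines them. The main new ingredient is the size of the radiation.

\subsubsection{The profile and its radiation}
In Fourier variables the linear self-similar operator is an ordinary differential operator of first order. We glue its solutions from $\xi=0$ and from $\xi=\infty$. The mismatch $a(b)$ is an oscillatory integral of the nonlinearity, with a saddle at the root $e^{-i\pi/\beta}$ of $1+\xi^\beta$. For $\beta<2$ this point lies beyond the imaginary axis. To reach it we must continue the nonlinearity analytically, although it is not a polynomial and the profile decays only algebraically.

We do this by splitting the profile into a holomorphic tail and a remainder whose square is negligible. The result is $|a(b)|^2\simeq b^{-1}e^{-2\pi/(\beta b)}$. Reading off an exponentially small term at a complex point is the classical idea of asymptotics beyond all orders \cite{KS}.

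\subsubsection{The dynamics}
Let $s$ be the rescaled time. The local virial estimate gives $b_s\gtrsim-|a(b)|^2$. Conversely, mass flows to low frequencies at an average rate at least $b|a(b)|^2$. We measure this flux with a Fourier multiplier, which commutes with $|D|^\beta$. Together these facts give $b\sim2\pi/(\beta\log s)$.

\subsubsection{The whole range}
Following \cite{ND}, we use a virial field whose defect vanishes like $|x|^\beta$ and controls the virial itself. In a logarithmic variable we identify this defect with the energy of a function of half the mass, to which \eqref{GN} applies. A cascade through dyadic scales then gives blow-up, also for $\beta=1$.

\subsection{Notation and known facts}
We write $A\simeq B$ for $A\lesssim B\lesssim A$, and $A\sim B$ for $A/B\to1$. We put $(f,g)=\Re\int f\bar g$, $\hat f(\xi)=\int fe^{-iy\xi}dy$, and
\[
N(z)=|z|^{2\beta}z,\quad \Lambda=\tfrac12+y\partial_y,\quad A=-i\Lambda,\quad D=-i\partial_y,\quad H_b=|D|^\beta+1+bA,
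\]
\[
\theta_*=\frac\pi\beta,\qquad \Gamma(b)=\frac1{|b|}e^{-2\theta_*/|b|},\qquad \cN(f)^2=\|\Db f\|_2^2+\int|f|^2e^{-|y|},
\]
with $\Gamma(0)=0$. For $f=f_1+if_2$ let
\[
\mathbf Lf=(|D|^\beta+1-N'(Q))f=L_+f_1+iL_-f_2 .
\]
The letter $\delta$ stands for quantities that tend to $0$ with $\alpha_0$. For $\beta>1$, the Morrey and Gagliardo--Nirenberg inequalities give
\begin{equation}\label{morrey}
|f(y)|\lesssim\jy^{\frac{\beta-1}2}\cN(f),\qquad\|\jy^{-1}f\|_2\lesssim\cN(f),\qquad\|f\|_\infty\lesssim\|f\|_2^{1-\frac1\beta}\cN(f)^{\frac1\beta}.
\end{equation}

We use the following results of \cite{FL} and \cite{Lan}, valid for $\beta$ close to $2$.

\begin{itemize}
\item[(K1)] We have $\ker L_+=\R Q'$, $\ker L_-=\R Q$, $L_-\ge0$, $L_+\ge0$ on $Q^\perp$, and $L_+\Lambda Q=-\beta Q$. There are an even $S_1\perp Q$ and an odd $G_1$ with $L_-S_1=\Lambda Q$ and $L_-G_1=-Q'$. Each $f\in\{Q,S_1,G_1\}$ satisfies $|\partial^kf|\lesssim_k\jy^{-1-\beta-k}$.
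\item[(K2)] As $\beta\to2$, $Q_\beta\to Q_2=3^{1/4}\cosh(2y)^{-1/2}$ in $H^1$, and $Q_\beta\le C\jy^{-1-\beta}$ with $C$ independent of $\beta$.
\item[(K3)] (Spectral property.) The form
\[
\mathbf H(f)=\|\Db f\|_2^2+2\int yQ'Q^{2\beta-1}\big((2\beta+1)f_1^2+f_2^2\big)
\]
satisfies $\mathbf H(f)\gtrsim\cN(f)^2$ if $f$ is orthogonal to $Q$, $G_1$, $i\Lambda Q$ and $i\Lambda^2Q$.
\item[(K4)] Under \eqref{hyp} with $\alpha_0$ small, $T<\infty$. For all $t$, $u(t)$ is $\delta$-close to $Q$ in $H^{\beta/2}$ up to scaling, translation and phase.
\end{itemize}

By (K1), $c_1:=(S_1,\Lambda Q)>0$ and $(G_1,Q')<0$. Also $(Q,\Lambda^2Q)=-\|\Lambda Q\|_2^2\ne0$. On $Q^\perp$ the form of $\mathbf L$ is nonnegative, with null space spanned by $\Lambda Q,Q',iQ$. The usual compactness argument therefore gives
\begin{equation}\label{coer}
(\mathbf Lf,f)\ge c\|f\|_{H^{\beta/2}}^2-C\big[(f,Q)^2+(f,\Lambda Q)^2+(f,G_1)^2+(f,i\Lambda^2Q)^2\big].
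\end{equation}

\section{Construction of the blow-up profile}\label{S2}

In this section $\kappa:=2-\beta\in(0,10^{-2}]$. We identify an even function $w$ with $g=\hat w|_{(0,\infty)}$. On functions of $\xi$, $\Lambda$ means $\frac12+\xi\partial_\xi$, so that $\widehat{\Lambda w}=-\Lambda\hat w$. Put
\[
m=1+\xi^\beta,\qquad\Phi=\log\xi+\frac{\xi^\beta}\beta,\qquad e_b=\xi^{-1/2}e^{i\Phi/b},\qquad Bg=\Lambda(g/m).
\]
Then $H_b$ becomes $m+ib\Lambda$, which annihilates $e_b$. If $(m+ib\Lambda)U=g$, then integration by parts gives
\begin{equation}\label{ibp}
\int U\varphi\,d\xi=\int\Big(\frac{g\varphi}m+ibU\,B\varphi\Big)d\xi-ib\Big[\frac{\xi U\varphi}m\Big].
\end{equation}
Fix a smooth $\chi$ equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Define the even function $\psi_b$ by $\hat\psi_b=ib\,\xi\chi'e_b$.

Let $X^{j,\sigma}$ be the space with norm $[g]_j+\sum_{k\le j}\|\xi^\sigma\partial^kg\|_{L^2(1/4,\infty)}$, where
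\[
[g]_j=|g(0)|+\sum_{k\le j}\ \sup_{0<\xi<3/4}\xi^{-\beta}\big|(\xi\partial_\xi)^k(g-g(0))\big| .
\]
Directly from the definition, the following maps are bounded:
\[
m^{-1}:X^{j,\sigma}\to X^{j,\sigma+\beta},\qquad\Lambda:X^{j+1,\sigma+1}\to X^{j,\sigma},\qquad B:X^{j+1,\sigma}\to X^{j,\sigma+\beta-1}.
\]
For even functions, $\jy^{-j-1}H^\sigma\subset X^{j,\sigma}$ if $j\ge2$. Also $X^{j,\sigma}\subset\jy^{-j}H^\sigma$ if $j\le2$, because $\xi^{\beta-2}$ is square integrable near $0$.

\begin{proposition}[The profile and its radiation]\label{P1}
For $\beta$ close to $2$ there is a $C^1$ map $b\mapsto W_b\in X^{3,2}$, defined near $0$, with $W_0=Q$, $\partial_bW_b|_{b=0}=iS_1$ and $W_{-b}=\overline{W_b}$, such that for $b>0$
\begin{equation}\label{Psi}
\Psi_b:=H_bW_b-N(W_b)=a(b)\psi_b+i\nu(b)e^{-y^2},\qquad|\nu(b)|\lesssim b^3|a(b)|,
\end{equation}
and
\begin{equation}\label{amp}
\Big|\frac{a(b)}{a_0(b)}-k_*\Big|\le\frac{k_*}2 .
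\end{equation}
Here $k_*=\int Q_2^5\cosh y\,dy>0$ and
\[
a_0(b)=-i\sqrt{\frac{2\pi}{\beta b}}\exp\Big(-\frac{\theta_*}b+\frac i{\beta b}+\frac{i\pi}4-\frac{i\theta_*}2\Big).
\]
\end{proposition}

Thus $|a(b)|^2\simeq\Gamma(b)$. The function $\Lambda\hat\psi_b$ is bounded and supported in $[\frac14,\frac12]$. Hence, for either sign of $b$,
\begin{equation}\label{Psib}
\|\Psi_b\|_2+\|\hat\Psi_b\|_\infty\lesssim\sqrt{\Gamma(b)},\qquad|(\Lambda\Psi_b,f)|\lesssim\sqrt{\Gamma(b)}\,\cN(f).
\end{equation}

\subsection{The linear problem}
The equation $(m+ib\Lambda)U=g$ has the two solutions
\[
\sR^0g(\xi)=\frac{e_b(\xi)}{ib}\int_0^\xi\frac{g}{e_b}\frac{d\eta}\eta,\qquad
\sR^\infty g(\xi)=-\frac{e_b(\xi)}{ib}\int_\xi^\infty\frac g{e_b}\frac{d\eta}\eta ,
\]
where integrals at infinity are improper. Their difference is
\[
\sR^0g-\sR^\infty g=a[g]e_b,\qquad a[g]=\frac1{ib}\int_0^\infty g\,e^{-i\Phi/b}\xi^{-1/2}d\xi .
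\]
Put $\sR_b=\chi\sR^0+(1-\chi)\sR^\infty$ for $b\neq0$, and $\sR_0=m^{-1}$. Then
\begin{equation}\label{inv}
H_b\sR_bf=f+a[\hat f]\psi_b .
\end{equation}

\begin{lemma}\label{L1}
The map $b\mapsto\sR_b$ is $C^1$ from $(-1,1)$ to $\mathcal L(X^{8,2},X^{3,2})$, with derivative $-im^{-1}B$ at $0$. For even $f$, with an absolute constant $C$,
\begin{equation}\label{real}
\|\jy^2\sR_bf\|_\infty+|a[\hat f]|\le C\|\jy^4f\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\sR$ be $\sR^0$ or $\sR^\infty$. Apply it to $(m+ib\Lambda)(g/m)=g+ibBg$, and use $ib\Lambda\sR g=g-m\sR g$. This gives
\begin{equation}\label{id}
\sR=m^{-1}-ib\,\sR B,\qquad\Lambda\sR=m\,\sR B,\qquad a[g]=-ib\,a[Bg].
\end{equation}
If $|g|\le\xi^\beta$, then $|\sR^0g|\le|b|^{-1}\xi^\beta$. Also $(1+ib/2)\sR^01=1-\sR^0\xi^\beta$. Hence $[\sR^0g]_0\lesssim|b|^{-1}[g]_0$. Next,
\[
|\sR^\infty g(\xi)|\le|b|^{-1}\int_0^\infty e^{t/2}|g(e^t\xi)|dt .
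\]
For $\sigma>0$, with norms taken on $(\frac14,\infty)$, the Minkowski and Cauchy--Schwarz inequalities give $\|\xi^\sigma\sR^\infty g\|_2+\|\sR^\infty g\|_\infty\lesssim|b|^{-1}\|\xi^\sigma g\|_2$. By induction on $j$, using the second identity in \eqref{id}, $\sR_b$ has norm $O(|b|^{-1})$ on $X^{j,\sigma}$.

The first identity now shows that $\sR_b:X^{3,0}\to X^{2,\beta-1}$ is uniformly bounded, and the third shows the same for $a[\cdot]$ on $X^{3,0}$. Since $\beta-1>\frac12$, this proves \eqref{real}.

Finally,
\[
\sR_b=m^{-1}(1-ibB-b^2B^2)+ib^3\sR_bB^3,\qquad B^3:X^{8,2}\to X^{5,4}.
\]
Both $\sR^0$ and $\sR^\infty$ satisfy $\sR(b)-\sR(b')=-i(b-b')\sR(b)\Lambda\sR(b')$. So for $b\ne0$ the operator $\sR_b:X^{5,4}\to X^{3,2}$ is $C^1$ in $b$, with derivative $O(b^{-2})$. The last term above is therefore $O(b^2)$, with derivative $O(b)$.
\end{proof}

The next lemma describes $\sR_bf$ to exponential accuracy. Let $b>0$, $Y\ge10$, and
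\[
\mu=\tfrac{11}{10},\qquad\varpi(y)=\exp\min\Big(\mu|y|,\frac{\theta_*}b\Big).
\]
For $\theta\in\{\theta_*,\pi-\theta_*\}$ put
\[
q_\theta=e^{i(\theta-\pi/2)},\qquad\Pi_\theta=\{y\in\mathbb C:\Re(q_\theta y)>Y/2\}.
\]
Complex conjugation exchanges these two half-planes. Let $\mathcal S$ be the set of even functions $f$ that vanish on $[-Y,Y]$ and, for both values of $\theta$, can be written on $(Y,\infty)$ as $f=f_\theta+r_\theta$, where
\begin{equation}\label{class}
f_\theta\text{ is holomorphic in }\Pi_\theta,\qquad|f_\theta|\le\kappa^2|y|^{-8}\text{ in }\Pi_\theta,\qquad|r_\theta|\le y^{-5}\varpi^{-1}.
\end{equation}
By Montel's theorem, $\mathcal S$ is closed in $\jy^{-4}L^2$. Set
\[
\tau_\beta=\frac{\sin(\pi\beta/2)}\pi\int_0^\infty r^\beta e^{-r}dr\simeq\kappa .
\]

\begin{lemma}[Tail and remainder]\label{L2}
Let $\kappa$ be small depending on $Y$, and let $b>0$ be small depending on $Y$ and $\beta$. Let $f\in\mathcal S$, let $\fin$ be even with $|\fin|\le30e^{-2|y|}$, and put $w=\sR_b(\fin+f)$. For each $\theta$ we have $w=T_\theta+Z_\theta+\tilde Z_\theta$ on $(Y,\infty)$, where $T_\theta$ and $Z_\theta$ are entire and
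\begin{align}
&\Big|\frac{T_\theta(y)}{\tau_\beta y^{-1-\beta}}-\int\fin\Big|\le\frac CY+C_Y\kappa+C_{Y,\beta}b&&\text{in }\Pi_\theta,\label{tail}\\
&|Z_\theta|\le C|y|^2&&\text{in }\Pi_\theta,\label{Zc}\\
&|Z_\theta|+|\tilde Z_\theta|\le C\varpi^{-1/2},\qquad|\tilde Z_\theta|\le Cy\varpi^{-1}&&\text{on }(Y,\infty).\label{Zr}
\end{align}
Moreover,
\begin{equation}\label{amp2}
\Big|\frac{a[\hat f_{\rm in}+\hat f]}{a_0(b)}-\int\fin(y)\cos(e^{-i\theta_*}y)dy\Big|\le\frac CY+C_Y\kappa+C_{Y,\beta}\sqrt b .
\end{equation}
The constant $C$ is absolute.
\end{lemma}

The proof is given in Appendix \ref{AA}.

\subsection{Proof of Proposition \ref{P1}}
\mbox{}

\step{Step 1: Existence.}
We solve for $(W,\nu)\in X^{3,2}\times\R$ the system
\begin{equation}\label{fix}
W=\sR_b\big(N(W)+i\nu e^{-y^2}\big),\qquad(W,iQ)=0 .
\end{equation}
We have $N\in C^4(\R^2)$ and $N(w)=\jy^{-4\beta-2}N(\jy^2w)$. So $N$ is $C^1$ from $X^{3,2}$ to $\jy^{-9}H^2\subset X^{8,2}$.

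For $b=0$ the pair $(Q,0)$ is a solution. The operator $m^{-1}N'(Q)$ is compact on $X^{3,2}$, since it factors through the compact embedding $\jy^{-9}H^2\subset\jy^{-4}H^1$. The linearized system is thus Fredholm of index zero. Its kernel consists of the pairs with $w$ even, $\mathbf Lw=i\nu e^{-y^2}$ and $(w,iQ)=0$. Pairing with $iQ$ gives $\nu=0$, and then $w=0$ by (K1).

The implicit function theorem gives $(W_b,\nu(b))$, and uniqueness gives $W_{-b}=\overline{W_b}$. Differentiating at $b=0$, we find $\mathbf L\partial_bW=i\Lambda Q+i\nu'e^{-y^2}$, so $\partial_bW=iS_1$. The formula for $\Psi_b$ follows from \eqref{inv}. Finally, $\Im\int\Psi_b\overline{W_b}=0$, while $\int\psi_b\overline{W_b}=O(b^3)$ by two applications of \eqref{ibp}. This gives the bound on $\nu$.

\step{Step 2: Invariance of $\mathcal S$.}
We take $Y$ large, then $\kappa$ small, then $b$ small. In this step and the next, constants are absolute. Put
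\[
\fin=\mathbf 1_{|y|\le Y}N(W_b)+i\nu e^{-y^2},\qquad\mathcal Tf=\mathbf 1_{|y|>Y}N\big(\sR_b(\fin+f)\big).
\]
By (K2) and Step 1, $|W_b|\le C\jy^{-2}$, and $e^{2|y|}(\fin-\mathbf 1_{|y|\le Y}Q_2^5)$ is uniformly as small as we wish. In particular Lemma \ref{L2} applies.

We claim that $\mathcal T\mathcal S\subset\mathcal S$. Let $f\in\mathcal S$ and $w=\sR_b(\fin+f)$, so that $|w|\le C\jy^{-2}$ by \eqref{real}. Fix $\theta$. Write $T=T_\theta$, $Z=Z_\theta$, and
\[
T^*(y)=\overline{T_{\pi-\theta}(\bar y)},\qquad Z^*(y)=\overline{Z_{\pi-\theta}(\bar y)} .
\]
By \eqref{tail}, in $\Pi_\theta$ both $T$ and $T^*$ equal $\tau_\beta(\int Q_2^5)y^{-1-\beta}$ up to a relative error $\frac1{10}$. Let $n(z_1,z_2)=z_1^{\beta+1}z_2^\beta$. With the powers continued from their principal values on $(Y,\infty)$, the function
\[
F=n(T,T^*)+\partial_1n(T,T^*)Z+\partial_2n(T,T^*)Z^*
\]
is holomorphic in $\Pi_\theta$. By \eqref{Zc},
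\[
|F|\le C\kappa^{2\beta}|y|^{2-2\beta(1+\beta)}\le\kappa^2|y|^{-8}.
\]

For real $y>Y$ put $z=|w-T|+|\bar w-T^*|$. Then $z\le C\min(\varpi^{-1/2},y^{-2})$ by \eqref{Zr}, and
\[
\big|N(w)-n(T,T^*)-\partial_1n(T,T^*)(w-T)-\partial_2n(T,T^*)(\bar w-T^*)\big|\le Cz^2(|T|+z)^{2\beta-1}.
\]
Indeed, if $z\le|T|/10$ this is Taylor's formula, since $N(w)=n(w,\bar w)$. Otherwise every term on the left is $O(z^{2\beta+1})$. Using \eqref{Zr} once more,
\[
|N(w)-F|\le C\big(y^{-2(2\beta-1)}+y|T|^{2\beta}\big)\varpi^{-1}\le CY^{-1/2}y^{-5}\varpi^{-1}.
\]
For $Y$ large this proves the claim.

\step{Step 3: The amplitude.}
By \eqref{fix}, $f^*=\mathbf 1_{|y|>Y}N(W_b)$ is a fixed point of $\mathcal T$. For $f\in\mathcal S$, \eqref{real} gives
\[
\|\jy^4(\mathcal Tf-f^*)\|_2\le C\|y^{2-4\beta}\|_{L^2(Y,\infty)}\|\jy^4(f-f^*)\|_2\le\tfrac12\|\jy^4(f-f^*)\|_2 .
\]
Hence $f^*=\lim_k\mathcal T^k0$ belongs to $\mathcal S$. Apply \eqref{amp2} with $f=f^*$. With our order of choices, the integral in \eqref{amp2} is as close to $k_*$ as we wish. This proves \eqref{amp}. \qed

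\section{Modulation theory}

In this section and the next two, $\beta$ is fixed close to $2$ and constants may depend on it. The solution satisfies \eqref{hyp}, and $E_0=E(u_0)$, $P_0=P(u_0)$.

\subsection{Geometrical decomposition}
By (K4) and the implicit function theorem, there are $C^1$ parameters $b,\gamma,\lambda,x$ such that
\[
u(t,x)=\frac{e^{i\gamma(t)}}{\lambda(t)^{1/2}}\,v\Big(t,\frac{x-x(t)}{\lambda(t)}\Big),\qquad v=W_{b(t)}+\e,\qquad|b|+\|\e\|_{H^{\beta/2}}\le\delta,
\]
and
\begin{equation}\label{orth}
(\e,i\Lambda W_b)=(\e,i\Lambda^2Q)=(\e,\Lambda Q)=(\e,G_1)=0 .
\end{equation}
Indeed, at $Q$ the derivatives of $\e$ in $b,\gamma,\lambda,x$ are $-iS_1,-iQ,\Lambda Q,Q'$. The Jacobian of \eqref{orth} is therefore triangular with nonzero diagonal.

We write $W=W_b$, $\Psi=\Psi_b$, $\Gamma=\Gamma(b)$ and $\cN=\cN(\e)$. Note that $\lambda^\beta|E_0|=|E(v)|\le\delta$ and $(\e,i\Lambda Q)=O(|b|\cN)$. By \eqref{morrey},
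\begin{equation}\label{nl}
\|\e\|_\infty\le\delta,\qquad\int|\e|^{2\beta+2}\le\delta\cN^2,\qquad\int|\e|^{2\beta+1}\lesssim\cN^{2-1/\beta}.
\end{equation}

\subsection{Modulation estimates}
Let $ds/dt=\lambda^{-\beta}$ and
\[
p_1=\gamma_s-1,\qquad p_2=-\frac{\lambda_s}\lambda-b,\qquad p_3=-\frac{x_s}\lambda,\qquad\mathcal P=p_1+p_2A+p_3D .
\]
Then $iv_s=H_bv-N(v)+\mathcal Pv$, that is,
\begin{equation}\label{eps}
i\e_s=(H_b+\mathcal P)\e+\Sigma,\qquad\Sigma=\Psi-\big(N(W+\e)-N(W)\big)-ib_s\partial_bW+\mathcal PW .
\end{equation}
All time derivatives below are justified in the original variables, where $u$ is $C^1$ with values in $H^{-\beta/2}$.

\begin{lemma}\label{L3}
With $\rho=(\e,S_1)/c_1$, we have
\begin{align}
|b_s|+|p|&\lesssim\cN+\sqrt\Gamma,\label{m1}\\
|p_2+\rho_s|&\lesssim|b|\cN+\cN^2+|b_s|+\sqrt\Gamma,\label{m2}\\
|p_3|&\lesssim\lambda|P_0|+\delta\cN+\sqrt\Gamma,\label{m3}\\
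|(\e,Q)|&\lesssim\lambda^\beta|E_0|+\delta\cN+\sqrt\Gamma.\label{m4}
\end{align}
\end{lemma}

\begin{proof}
Let $h$ be one of $\Lambda W,\Lambda^2Q,i\Lambda Q,iG_1,iS_1$. By \eqref{eps}, \eqref{morrey} and \eqref{Psib},
\begin{align*}
(i\e_s,h)={}&(\mathbf L\e,h)+(b_sS_1+p_1Q-ip_2\Lambda Q-ip_3Q',h)\\
&+O\big((|b|+\cN)(\cN+|p|)+\delta|b_s|+\sqrt\Gamma\big),
\end{align*}
and $(\mathbf L\e,h)=O(\cN)$. By \eqref{orth}, the left side is $O(\delta|b_s|)$ for the first $h$ and zero for the next three. This nearly triangular system gives \eqref{m1}. The choice $h=iS_1$ gives \eqref{m2}, because $(\mathbf L\e,iS_1)=(\e,i\Lambda Q)$.

The choice $h=iG_1$ gives $|p_3|\lesssim|(\e,iQ')|+\delta\cN+\sqrt\Gamma$. Since $W$ is even,
\[
\lambda P_0=2(DW,\e)+(D\e,\e),\qquad|(D\e,\e)|\le\|\e\|_2^{2-2/\beta}\cN^{2/\beta}\le\delta\cN .
\]
This proves \eqref{m3}. Finally, $E'(W)=\Psi-W-bAW$, so
\[
\beta E(W)=(E'(W),\Lambda W)=(\Psi,\Lambda W)=O(\sqrt\Gamma).
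\]
The expansion $\lambda^\beta E_0=E(W)+(E'(W),\e)+O(\cN^2)$ now gives \eqref{m4}.
\end{proof}

By (K4), $\lambda\to0$ as $t\to T$. Since $\lambda_s/\lambda$ is bounded, $s\to\infty$.

\section{The local virial argument and the mass flux}

\subsection{The virial estimate}
Put $\cE_0=\cN^2+\lambda^\beta|E_0|$. The following computation goes back to \cite{MR1}, and to \cite{Lan} for \eqref{CP}.

\begin{proposition}[Local virial estimate]\label{P2}
For $s$ large,
\begin{equation}\label{vir}
c_0\cE_0-C_0\Gamma\le b_s\le C_0(\cE_0+\Gamma).
\end{equation}
Moreover $b>0$ for $s$ large, and
\begin{equation}\label{low}
\liminf_{s\to\infty}b(s)\log s\ge2\theta_* .
\end{equation}
\end{proposition}

\begin{proof}
\step{Step 1: The identity.}
Pair the equation for $v$ with $\Lambda W$. By \eqref{orth},
\[
(iv_s,\Lambda W)=b_s\big[(i\partial_bW,\Lambda W)-(i\e,\Lambda\partial_bW)\big]=-(c_1+O(\delta))b_s .
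\]
From $(E'(v),\Lambda v)=\beta E(v)$ we get
\[
(E'(v),\Lambda W)=\beta E(v)+(\Lambda E'(W),\e)-\mathcal Q,
\]
where $\mathcal Q=(E'(v)-E'(W),\Lambda\e)$. An integration by parts gives
\begin{align*}
\mathcal Q={}&\frac\beta2\|\Db\e\|_2^2-\beta\int\Big(\frac{|v|^{2\beta+2}-|W|^{2\beta+2}}{2\beta+2}-\Re(N(W)\bar\e)\Big)\\
&+\big(N(v)-N(W)-N'(W)\e,\Lambda W\big).
\end{align*}
In this form the identity extends by density to all $\e\in H^{\beta/2}$. Taylor's formula and \eqref{nl} give $\mathcal Q=\frac\beta2\mathbf H(\e)+O(\delta\cN^2)$.

The functions $W$, $AW$ and $DW$ are orthogonal to $\Lambda W$. Using $E'(W)=\Psi-W-bAW$, we arrive at
\[
(c_1+O(\delta))b_s=\beta\lambda^\beta|E_0|+\frac\beta2\mathbf H(\e)-(\Lambda\Psi,\e)-(\e,\mathcal P\Lambda W)+O(\delta\cN^2).
\]
By \eqref{orth}, $(\e,\Lambda W)$ and $(\e,A\Lambda W)$ are $O(\delta\cN)$. So by \eqref{Psib}, \eqref{m1} and \eqref{m3}, the third and fourth terms are $O(\delta\cN^2+\sqrt\Gamma\cN+\lambda|P_0|\cN)$. By (K3), \eqref{orth} and \eqref{m4},
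\[
\mathbf H(\e)\ge c\cN^2-C\Gamma-C(\lambda^\beta E_0)^2 .
\]
Since $\beta<2$ and $\lambda\to0$, we have $\lambda^2P_0^2=o(\lambda^\beta|E_0|)$. Young's inequality now gives \eqref{vir}.

\step{Step 2: The sign and size of $b$.}
By \eqref{vir}, $b_s>0$ at every large zero of $b$, so $b$ eventually has one sign. Also $\int_{s_1}^s\cE_0\lesssim1+\int_{s_1}^s\Gamma$. Hence \eqref{m2} gives
\[
\log\frac{\lambda(s_1)}{\lambda(s)}=\int_{s_1}^s(b+p_2)\le C+\int_{s_1}^s(b+\delta|b|).
\]
As $\lambda\to0$, the sign is positive. Finally, by \eqref{vir} the function $z=e^{2\theta_*/b}$ satisfies $z_s\le C(\log z)^3$. So $\log z\le(1+o(1))\log s$, which is \eqref{low}.
\end{proof}

\subsection{The mass flux}
From now on $s$ is large. Put
\[
\phi(z)=e^{-\sqrt z},\qquad\phi_1(z)=-z\phi'(z)=\tfrac12\sqrt z\,e^{-\sqrt z},\qquad L=b^{-8}e^{-\rho}\simeq b^{-8},
\]
\[
\cM=(\phi(L|D|)\e,\e),\qquad\cF=(\phi_1(L|D|)\e,\e).
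\]
Thus $\cM$ is the low frequency mass. Since $\phi^2/\phi_1$ is integrable, the Cauchy--Schwarz inequality gives
\begin{equation}\label{L1b}
\|\phi(L|\xi|)\hat\e\|_{L^1}\lesssim(\cF/L)^{1/2}.
\end{equation}
To detect the radiation, take $K\ge2$ and define an even function $\zeta$ and a number $\cG$ by
\[
\hat\zeta=-ia_0(b)\chi_1e_b,\qquad\chi_1(\xi)=\chi(\xi/K)-\chi(\xi/b^8),\qquad\cG=(i\e,\zeta).
\]

\begin{lemma}\label{L4}
With positive constants $c_2,C_2$ independent of $K$,
\begin{align}
\cM_s&\ge\tfrac14b\cF-Cb^2(\cN^2+\Gamma),\label{flux}\\
\cG_s&\ge c_2b\Gamma-C_2b(\cF+K^{-\beta}\cN^2)-C_Kb^2(\cN^2+\Gamma).\label{rad}
\end{align}
Moreover $|\cG|\le C_Kb^{-C}\sqrt\Gamma\cN$.
\end{lemma}

\begin{proof}
The only part of $H_b+\mathcal P$ that does not commute with $\phi(L|D|)$ is $(b+p_2)A$. So \eqref{eps} gives
\[
\cM_s=\Big(b+p_2-\frac{L_s}L\Big)\cF+2(-i\Sigma,\phi(L|D|)\e).
\]
By \eqref{m2} and \eqref{vir}, the coefficient of $\cF$ is
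\[
b+(p_2+\rho_s)+8\frac{b_s}b\ge b-C(b\cN+\cE_0+\sqrt\Gamma)+\frac8b(c_0\cE_0-C_0\Gamma)\ge\frac b2 .
\]
By \eqref{Psib}, \eqref{nl} and \eqref{m1}, $\|\hat\Sigma\|_\infty\lesssim\cN+\sqrt\Gamma$. Now \eqref{flux} follows from \eqref{L1b} and Young's inequality.

Next,
\[
\cG_s=(\Sigma,\zeta)+(\e,H_b\zeta)+(\e,\mathcal P\zeta)+b_s(i\e,\partial_b\zeta).
\]
The function $\hat\zeta$ is supported in $b^8/4\le|\xi|\le K$. So the pairings of $\e$ or $i\e$ with $\zeta$, $A\zeta$, $D\zeta$ and $\partial_b\zeta$ are $O_K(b^{-C}\sqrt\Gamma\cN)$. This bounds $\cG$. With \eqref{m1}, it also shows that the last two terms are $O_K(b^2(\cN^2+\Gamma))$.

We have $|\widehat{H_b\zeta}|=b|a_0|\xi^{1/2}|\chi_1'|$, which is supported where $\xi\simeq1/L$ or $\xi\simeq K$. Hence
\[
|(\e,H_b\zeta)|\lesssim b\sqrt\Gamma\big(\sqrt\cF+K^{-\beta/2}\cN\big).
\]
The main term is contained in $(\Sigma,\zeta)$. Since $\chi_1=1$ on the support of $\chi'$, \eqref{amp} gives
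\[
(a\psi_b,\zeta)=\frac b\pi\Re(a\bar a_0)\gtrsim b\Gamma .
\]
For the other terms of $\Sigma$, a direct bound and two applications of \eqref{ibp} give
\[
|\zeta(y)|\lesssim_K\sqrt\Gamma\min(1,b^2\jy^2),\qquad|(h,\zeta)|\lesssim_Kb^2\sqrt\Gamma\,\|h\|_{X^{2,0}} .
\]
Also $(DW,\zeta)=0$ by parity, and $|N(W+\e)-N(W)|\lesssim\jy^{-4\beta}|\e|+|\e|^{2\beta+1}$. Using \eqref{Psi}, \eqref{nl}, \eqref{m1} and Young's inequality, we find
\[
|(\Sigma-a\psi_b,\zeta)|\lesssim_Kb^2\sqrt\Gamma(\cN+\sqrt\Gamma)+\sqrt\Gamma\cN^{2-1/\beta}\lesssim b^2(\cN^2+\Gamma)+b^{-C}\Gamma^\beta .
\]
The last term is $O(b^2\Gamma)$, and \eqref{rad} follows.
\end{proof}

\section{Proof of Theorem \ref{T1}}

\subsection{A Lyapunov functional}
Choose $\eta_1=c_2/(2C_0)$. Then choose $K$ with $C_2K^{-\beta}\le\eta_1c_0/2$, and $\eta_2>0$ with $\eta_2C_2\le\frac18$ and $\eta_1\eta_2\le c_1$. We take $\alpha_0$ small after these choices. Define $\cE=\cE_0+\cF$ and
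\begin{align*}
\cJ&=M(u_0)-M(Q)-\cM-\eta_2\Big(\cG+\frac{\eta_1}2b^2\Big),\\
I(b)&=2E(W_b)+M(W_b)-M(Q)-\frac{\eta_1\eta_2}2b^2 .
\end{align*}
Then $I(0)=0$ and
\[
I'(b)=2(\Psi-bAW,\partial_bW)-\eta_1\eta_2b=(2c_1-\eta_1\eta_2+o(1))b\simeq b .
\]

\begin{proposition}\label{P3}
For $s$ large,
\begin{gather}
\cJ_s\le-cb(\cE+\Gamma),\label{J1}\\
c\cE-b^{-C}\Gamma\le\cJ-I(b)\le b^{-C}(\cE+\Gamma).\label{J2}
\end{gather}
\end{proposition}

\begin{proof}
For \eqref{J1}, add \eqref{flux}, $\eta_2$ times \eqref{rad}, and $\eta_1\eta_2b$ times the lower bound in \eqref{vir}.

For \eqref{J2}, expand $M(u_0)+2\lambda^\beta E_0=M(v)+2E(v)$ at $W$. The linear term is $2(\Psi-bAW,\e)$, which equals $2(\Psi,\e)=O(\sqrt\Gamma\cN)$ by \eqref{orth} and \eqref{Psi}. So
\begin{equation}\label{J3}
\cJ-I(b)=2\lambda^\beta|E_0|+(\mathbf L\e,\e)-\cM+O\big(\delta\cN^2+b^{-C}\sqrt\Gamma\cN\big).
\end{equation}
Let $f=(1-\phi(L|D|))^{1/2}\e$. We have $\phi_1\le1-\phi\lesssim\phi_1+z^\beta$ and $0\le1-\sqrt{1-\phi}\le\phi$. With \eqref{L1b}, these give
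\[
\cF\le\|f\|_2^2\lesssim\cF+L^\beta\cN^2,\qquad\|\e-f\|_\infty\lesssim L^{-1/2}\|f\|_2 .
\]
Therefore
\[
(\mathbf L\e,\e)-\cM=(\mathbf Lf,f)+\big(\|\Db\e\|_2^2-\|\Db f\|_2^2\big)+O(L^{-1/2}\|f\|_2^2),
\]
and the middle term is nonnegative. The whole expression is at most $b^{-C}\cE$. The test functions in \eqref{coer} are integrable, so by \eqref{coer} and \eqref{orth} it is at least $c(\cN^2+\|f\|_2^2)-C(\e,Q)^2$. Inserting these bounds and \eqref{m4} in \eqref{J3} proves \eqref{J2}.
\end{proof}

\subsection{The exact rate}
By \eqref{J2} and the definition of $\cJ$, we have $0<\cJ\le\delta$. Define $\tilde b>0$ by $I(\tilde b)=\cJ$. The lower bound in \eqref{J2} gives $\tilde b\ge b-b^2$.

We claim that $\cE+\Gamma(b)\gtrsim b^C\Gamma(\tilde b)$. If $b\ge\tilde b-\tilde b^2$, then already $\Gamma(b)\gtrsim\Gamma(\tilde b)$. Otherwise $\cJ-I(b)\gtrsim\tilde b^3\ge\Gamma(\tilde b)$, and the upper bound in \eqref{J2} proves the claim.

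So \eqref{J1} gives $-\tilde b_s\gtrsim b^{C+1}\Gamma(\tilde b)$. By \eqref{low},
\[
\frac d{ds}e^{2\theta_*/\tilde b}\gtrsim b^{C+1}\gtrsim(\log s)^{-C-1}.
\]
Hence $\limsup\tilde b\log s\le2\theta_*$. Together with \eqref{low} and $\tilde b\ge b-b^2$, this yields
\[
b\sim\tilde b\sim\frac{2\pi}{\beta\log s}.
\]
Now \eqref{J2} gives $\cN=o(b)$, so $-\lambda_s/\lambda\sim b$ by \eqref{m1}. It follows that $\log|\log\lambda|\sim\log s$, and
\[
\frac d{dt}\big(\lambda^\beta\log|\log\lambda|\big)=\frac{\lambda_s}\lambda\Big(\beta\log|\log\lambda|+\frac1{\log\lambda}\Big)\to-2\pi .
\]
Integrating up to $T$ gives $\lambda^\beta\log|\log\lambda|\sim2\pi(T-t)$, which is equivalent to the stated law for $\lambda$. Since $\lambda^{\beta/2}\|\Db u\|_2\to\|\Db Q\|_2$, we obtain \eqref{law}. Also $|x_s|\lesssim\lambda$ is integrable, so $x(t)$ converges.

\subsection{The limiting profile}
We have
\[
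\int_t^T\|N(u)\|_1dt'\lesssim\int_s^\infty\lambda^{1/2}ds'\lesssim\frac{\lambda^{1/2}}b .
\]
By Duhamel's formula, $u(t)$ has a weak limit $u^*$ in $L^2$, and
\[
\big\|e^{it|\xi|^\beta}\hat u(t)-e^{iT|\xi|^\beta}\hat u^*\big\|_\infty\lesssim\lambda^{1/2}/b .
\]
Let $\ell=L\lambda$, which tends to $0$ faster than any power of $b$. Since $\hat W$ is bounded,
\[
\big|\cM^{1/2}-\|\phi(\ell|D|)^{1/2}u^*\|_2\big|\lesssim L^{-1/2}+\ell^{-1/2}\lambda^{1/2}/b\lesssim b^3 .
\]
On the other hand $\cJ\simeq b^2$, so $M(u_0)-M(Q)-\cM\simeq b^2$. Letting $s\to\infty$ gives $M(u^*)=M(u_0)-M(Q)$. It then follows that
\[
\big((1-\phi(\ell|D|))u^*,u^*\big)\simeq b^2 .
\]
If $u^*$ were in $H^\sigma$ for some $0<\sigma\le\frac14$, the left side would be $O(\ell^{2\sigma})$, which is impossible.

Finally, $u(t)$ minus the rescaled ground state tends weakly to $u^*$. Its mass is $M(v-Q)$, which tends to $M(u_0)-M(Q)=M(u^*)$ because $(v-Q,Q)\to0$. So the convergence is strong. \qed

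\section{Proof of Theorem \ref{T2}}

Now $1\le\beta<2$. Put
\[
h(x)=\tanh|x|,\qquad\Omega(x)=\int_0^xh^\beta,\qquad V(x)=x-\Omega(x),\qquad\Lambda_V=V\partial_x+\tfrac12V' .
\]
For an even function $u$, define $\tilde u$ on $\R$ by
\[
\tilde u(\tau)=h(x)^{1/2}u(x),\qquad\tau=\log\sinh x,\quad x>0 .
\]
Since $dx=h\,d\tau$, we have
\begin{equation}\label{half}
M(u)=2M(\tilde u),\qquad\int h^\beta|u|^{2\beta+2}dx=2\int|\tilde u|^{2\beta+2}d\tau .
\end{equation}

\begin{lemma}[The virial defect]\label{L5}
For even $u\in H^2(\R)$,
\[
2(|D|^\beta u,\Lambda_Vu)\le\beta\|\Db u\|_2^2-2\beta\|\Db\tilde u\|_2^2+CM(u).
\]
\end{lemma}

The proof is given in Appendix \ref{AB}. For $R>0$ let
\[
\cV_R(u)=-\Im\int RV(x/R)\,\bar uu_x\,dx .
\]
Bounded Lipschitz functions are multipliers of $H^{1/2}$. So by scaling
\begin{equation}\label{V1}
|\cV_R(u)|\le C_1\big(R\||D|^{1/2}u\|_2^2+M(u)\big).
\end{equation}
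In the variable $\tau$, $\cV_R(u)=-2\Im\int h^{-1}RV(x/R)\,\overline{\tilde u}\,\tilde u_\tau d\tau$. For $R=1,2$ the weight is bounded and Lipschitz in $\tau$. Hence
\begin{equation}\label{V2}
|\cV_1(u)|+|\cV_2(u)|\lesssim\|\tilde u\|_{H^{1/2}}^2 .
\end{equation}

Let $u$ be as in Theorem \ref{T2}, and suppose that $T=\infty$. By uniqueness $u$ is even.

\step{Step 1: A differential inequality.}
We claim that for all $R>0$, in the sense of distributions,
\begin{equation}\label{V3}
R^\beta\frac d{dt}\cV_R\ge2\beta R^\beta|E(u_0)|+c\big(|\cV_R|+|\cV_{2R}|\big)-C,
\end{equation}
where $c,C>0$ depend only on $\beta$ and $M(u_0)$. By scaling we may take $R=1$.

Let $u_\ell=j_\ell*u$, where $j_\ell$ is a standard even nonnegative mollifier supported in $[-\ell,\ell]$, and $\ell<\frac12$. Then
\[
\frac d{dt}\cV_1(u_\ell)=-2(|D|^\beta u_\ell,\Lambda_Vu_\ell)+\frac\beta{\beta+1}\int V'|u_\ell|^{2\beta+2}+r_\ell,
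\]
where $r_\ell=2(j_\ell*N(u)-N(u_\ell),\Lambda_Vu_\ell)$. By Lemma \ref{L5} and \eqref{half}, the right side is at least
\[
-2\beta E(u_\ell)+4\beta E(\tilde u_\ell)-C+r_\ell .
\]
Since $M(\tilde u_\ell)\le\frac12M(u_0)<M(Q)$, \eqref{GN} and \eqref{V2} give
\[
4\beta E(\tilde u_\ell)\ge c(|\cV_1(u_\ell)|+|\cV_2(u_\ell)|)-C .
\]

It remains to remove $r_\ell$ on a compact time interval. Put
\[
\omega(t,\ell)=\sup_{|z|\le2\ell}\|u(t,\cdot+z)-u(t)\|_2^2 .
\]
Expand $N$ at $u_\ell(x)$. The linear term disappears on averaging, so
\[
\|j_\ell*N(u)-N(u_\ell)\|_1\lesssim|\log\ell|^{1/2}\omega .
\]
For $\beta>1$ this uses only that $u$ is bounded. For $\beta=1$ it uses $\|u_\ell\|_\infty\lesssim|\log\ell|^{1/2}$ and $\|f\|_3^3\lesssim\|f\|_2^2\|f\|_{H^{1/2}}$. Also $\|\Lambda_Vu_\ell\|_\infty\lesssim\ell^{-1}$, and $\int_0^1\omega\,\ell^{-2}d\ell\lesssim\|u\|_{H^{1/2}}^2$. Therefore
\[
\int_0^{1/2}\|r_\ell\|_{L^1_t}\frac{d\ell}{\ell|\log\ell|^{1/2}}<\infty .
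\]
So $\|r_\ell\|_{L^1_t}\to0$ along some sequence $\ell\to0$, and \eqref{V3} follows.

\step{Step 2: The cascade.}
Let $c,C$ be as in \eqref{V3}. Fix $K>\max(2C/c,\,C_1M(u_0))$. Fix $R_0$ with $\beta R_0^\beta|E(u_0)|\ge C$, and put $R_n=2^{-n}R_0$. By \eqref{V3}, $\cV_{R_0}\ge K$ on some interval $[t_0,\infty)$.

By \eqref{V1}, there is $K'\ge K$ with $\cV_{R_n}(u_0)\ge-K'$ for all $n$. By \eqref{V3}, $\cV_{R_n}$ increases wherever it is below $-K$. So $\cV_{R_n}\ge-K'$ at all times.

Suppose $\cV_{R_{n-1}}\ge K$ on $[t_{n-1},\infty)$. Then \eqref{V3} gives $R_n^\beta\frac d{dt}\cV_{R_n}\ge C$ there. So $\cV_{R_n}\ge K$ on $[t_n,\infty)$, where
\[
t_n=t_{n-1}+R_n^\beta(K+K')/C .
\]
The times $t_n$ have a finite limit $t_\infty$, and $\cV_{R_n}(u(t_\infty))\ge K$ for all $n$. As $n\to\infty$ this contradicts \eqref{V1}. \qed

\appendix

\section{Proof of Lemma \ref{L2}}\label{AA}

Constants are absolute unless indicated. Fix $\theta\in\{\theta_*,\pi-\theta_*\}$ and write $q=q_\theta$. We extend $f_\theta$ and $r_\theta$ from $(Y,\infty)$ to even functions on $\R$ that vanish on $[-Y,Y]$.

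\step{Step 1: Continuation of the source.}
Let $t_\theta=r_\theta\mathbf 1_{\mu|y|>\theta_*/b}$. By \eqref{class} and \eqref{real},
\begin{equation}\label{tiny}
\|\sR_bt_\theta\|_\infty+|a[\hat t_\theta]|\lesssim e^{-\theta_*/b}.
\end{equation}
The Fourier transform of $\fin+f-t_\theta$ is $g=g_1+g_2$, where $g_1$ comes from $f_\theta$ and $g_2$ from $\fin+r_\theta-t_\theta$.

The function $g_2$ is even and holomorphic in $|\Im\xi|<\mu$. It is bounded up to the boundary together with two derivatives, and $|g_2-\hat f_{\rm in}|\lesssim Y^{-4}$ there.

In $g_1=\int_Y^\infty f_\theta(e^{-iy\xi}+e^{iy\xi})dy$, move the first integral to $Y+e^{-i\theta}\R_+$ and the second to $Y+e^{i(\pi-\theta)}\R_+$. Both rays lie in $\Pi_\theta$. This continues $g_1$ holomorphically to the interior of
\[
\mathcal D=\{\theta-\pi\le\arg\xi\le\theta,\ |\Im\xi|\le\mu\}.
\]
On $\mathcal D$ its derivatives of order at most $6$ are continuous and bounded by $C_Y\kappa^2\le1$. Also $g_1'(0)=0$. The functions $\sR^0g$ and $\sR^\infty g=\sR^0g-a[g]e_b$ then extend to $\mathcal D\setminus\{0\}$, and \eqref{ibp} and \eqref{id} remain valid there away from the zeros of $m$.

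\step{Step 2: The contours.}
For $\vartheta\in[\theta-\pi,\theta]$ with $|\vartheta|\ge\pi/4$, let $\gamma_\vartheta$ follow the ray $\arg\xi=\vartheta$ from $0$ to $|\Im\xi|=\mu$, and then go horizontally to $+\infty$. We have
\[
\Im\Phi(re^{i\vartheta})=\vartheta+r^\beta\sin(\beta\vartheta)/\beta ,
\]
so $|\Im\Phi|$ is nondecreasing along the ray. At a point $re^{\pm i\alpha}$ of the horizontal part, its derivative along the contour is
\[
r^{\beta-1}\sin((\beta-1)\alpha)-\frac{\sin\alpha}r\ge\frac\mu{r^2}\big((\beta-1)r^\beta-1\big)\gtrsim r^{\beta-2}.
\]
Here we used the concavity of the sine and $r\ge\mu$.

Let $U=\sR^0g$ in the upper half-plane and $U=\sR^\infty g$ in the lower one. Compute these integrals along $\gamma_\vartheta$. In both cases the exponential factor is at most $e^{-|\Im\Phi(\xi)-\Im\Phi(\eta)|}$. Hence
\begin{equation}\label{crude}
|bU(\xi)|\lesssim|\xi|^{1-\beta}\qquad(\xi\in\gamma_\vartheta,\ |\xi|\ge\tfrac12).
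\end{equation}
Since $\sin(\beta\alpha)\le\beta(\theta_*-\alpha)$ for $0\le\alpha\le\theta_*$, we also have
\begin{equation}\label{arc}
\theta_*+\Im\Phi(re^{-i\alpha})\ge(1-r^\beta)(\theta_*-\alpha).
\end{equation}

\step{Step 3: The amplitude.}
Take $\theta=\pi-\theta_*$ and move the integral defining $a[g]$ to $\gamma_{-\theta_*}$. On this contour $|e^{-i\Phi/b}|\le e^{-\theta_*/b}$. On its ray,
\[
e^{-i\Phi/b}=e^{-\theta_*/b}\,e^{i(r^\beta/\beta-\log r)/b}.
\]
The only stationary point is $r=1$, where the phase equals $1/\beta$ and has second derivative $\beta$. Away from it, one integration by parts gains a factor $b$. The resulting integral converges because $Bg=O(|\xi|^{1-\beta})$ at infinity. By stationary phase,
\[
a[g]=a_0(b)\big(g(e^{-i\theta_*})+O(\sqrt b)\big).
\]
With Step 1, this proves \eqref{amp2}. By \eqref{tiny} it also gives, for both values of $\theta$,
\begin{equation}\label{ab}
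|a[g]|\lesssim b^{-1}e^{-\theta_*/b}.
\end{equation}

\step{Step 4: The decomposition.}
Let $y>Y$. By \eqref{tiny}, \eqref{ab} and $\sR_bg=\sR^\infty g+a[g]\chi e_b$,
\[
2\pi w(y)=\int_0^\infty\sR^\infty g\,(e^{iy\xi}+e^{-iy\xi})d\xi+O(b^{-1}e^{-\theta_*/b}).
\]
We have $\sR^\infty g\to0$ as $\Re\xi\to\infty$ in $\mathcal D$. To see this, use the first identity in \eqref{id} and integrate first down to $\Im\xi=-\mu$ and then to the right. Along this path $\Im\Phi$ decreases.

So we can move the two terms to $\gamma_\theta$ and $\gamma_{\theta-\pi}$ respectively. Since $\int_{\gamma_\theta}|e_b||d\xi|\lesssim1$, we obtain
\[
2\pi w(y)=\int_{\gamma_\theta}Ue^{iy\xi}d\xi+\int_{\gamma_{\theta-\pi}}Ue^{-iy\xi}d\xi+O(b^{-1}e^{-\theta_*/b}).
\]
Let $2\pi\tilde Z_\theta$ be the sum of the error term and the two horizontal integrals. By \eqref{ibp} and \eqref{crude},
\[
|\tilde Z_\theta|\lesssim ye^{-\mu y}+b^{-1}e^{-\theta_*/b}\lesssim\min(y,b^{-1})\varpi^{-1}.
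\]
Since $\min(y,b^{-1})\le\log\varpi$, this gives the bounds for $\tilde Z_\theta$ in \eqref{Zr}.

On the rays write $\xi_+=re^{i\theta}$ and $\xi_-=re^{i(\theta-\pi)}$, with $0<r\le r_1=\mu/\sin\theta_*$. Then $e^{\pm iy\xi_\pm}=e^{-rqy}$. Let $\omega(r)$ be smooth, equal to $1$ for $r\le0.6$ and to $0$ for $r\ge0.62$. The rays contribute $T_\theta+Z_\theta$ to $w$, where
\begin{align*}
T_\theta&=\frac{e^{i\theta}}{2\pi}\int_0^{r_1}\omega\,\big[\sR^0g(\xi_+)-\sR^0g(\xi_-)\big]e^{-rqy}dr,\\
Z_\theta&=\frac{e^{i\theta}}{2\pi}\int_0^{r_1}\Big((1-\omega)\big[U(\xi_+)-U(\xi_-)\big]+\omega\,a[g]e_b(\xi_-)\Big)e^{-rqy}dr .
\end{align*}
Both are entire functions of $y$.

\step{Step 5: Bounds for $Z_\theta$.}
We first claim that
\begin{equation}\label{weak}
\Big|\int_{0.6}^{r_1}U(\xi_\pm)\varphi(r)dr\Big|\lesssim\|\varphi\|_{C^2}.
\end{equation}
Suppose that $\varphi(1)=\varphi'(1)=0$. Since $|m|\ge|1-r^\beta|$, the function $\varphi/m$ has Lipschitz norm $O(\|\varphi\|_{C^2})$. So \eqref{ibp} and \eqref{crude} give \eqref{weak}.

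It remains to treat affine $\varphi$, which is a polynomial in $\xi$. Deform the segment as follows: go along $|\xi|=0.6$ to $\arg\xi=\pm\pi/4$, then radially to $|\Im\xi|=\mu$, then horizontally to the endpoint. On this path $|m|\gtrsim1$, so \eqref{ibp} and \eqref{crude} apply again. This proves \eqref{weak}.

By \eqref{weak}, the first part of $Z_\theta$ is $O(|y|^2e^{-0.6\Re(qy)})$ in $\Pi_\theta$. For real $y$ this is $O(e^{-\mu y/2})$, hence $O(\varpi^{-1/2})$.

For the second part, \eqref{arc} and \eqref{ab} give $|b\,a[g]e_b(\xi_-)|\lesssim r^{-1/2}$ for $r\le1$. So by \eqref{ibp} this part is $O(|y|)$ in $\Pi_\theta$, and \eqref{Zc} follows.

For real $y$, write the second part as an average over $r_0\in[0.6,0.62]$ of the integrals of $a[g]e_be^{-iy\xi}$ from $0$ to $r_0e^{i(\theta-\pi)}$. Deform each path to $[0,r_0]$ followed by an arc $\xi=r_0e^{-i\alpha}$. On the arc, \eqref{arc} and the concavity of the sine give
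\[
\frac{\theta_*+\Im\Phi}b+r_0y\sin\alpha\ge0.6\Big(1-\frac\alpha{\theta_*}\Big)\frac{\theta_*}b+0.54\,\frac\alpha{\theta_*}\,\mu y\ge0.54\log\varpi .
\]
So $|b\,a[g]e_be^{-iy\xi}|\lesssim|\xi|^{-1/2}\varpi^{-0.54}$ on the whole path. Estimating either directly or after \eqref{ibp}, we bound the integral by
\[
C\min(b^{-1},y)\varpi^{-0.54}\lesssim\varpi^{-1/2}.
\]
This completes \eqref{Zr}.

\step{Step 6: The tail.}
Here $[\cdot]_j$ is taken along either ray, over $0<r\le0.62$. We claim that
\begin{equation}\label{exp}
[\sR^0g-g/m]_4\lesssim_\beta b .
\end{equation}
By \eqref{id}, $\sR^0g-g/m=-ibm^{-1}Bg-b^2\sR^0B^2g$ and $\Lambda\sR^0=m\sR^0B$. So it suffices to show that $[\sR^0k]_0\lesssim_\beta b^{-1}$ for $k=B^2g,\dots,B^6g$.

By Step 1, $k(0)=O(1)$ and $k-k(0)=O(r^\beta)$ for $r\le\frac34$. Hence $G=\sR^0k-k(0)/(1+ib/2)$ is the image under $\sR^0$ of an $O(r^\beta)$ function. If $\Im\Phi$ is nondecreasing along the ray, integration from $0$ gives $|G|\lesssim b^{-1}r^\beta$, as required.

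The only other ray is $\arg\xi=\theta_*-\pi$. There $\Im\Phi=\theta_*-\pi-d_\beta r^\beta$ with $0<d_\beta<1$. For $r^\beta\le b$ the same argument applies. At $r=\frac34$ we have $|\sR^0g|\lesssim b^{-1}$ by \eqref{crude}, \eqref{arc} and \eqref{ab}. Hence $|G|\lesssim b^{-7}$ there, by the first identity in \eqref{id}. Integrating inwards from this point gives, for $b^{1/\beta}\le r\le0.62$,
\[
|G|\lesssim r^{-1/2}\Big(b^{-7}e^{-d_\beta/(10b)}+\frac1b\int_r^{3/4}t^{\beta-1/2}e^{-d_\beta(t^\beta-r^\beta)/b}dt\Big)\lesssim_\beta b^{-1}r^\beta .
\]
This proves \eqref{exp}.

The values at $r=0$ agree on the two rays, and $g_2(\xi_+)=g_2(\xi_-)$. Moreover
\[
e^{i\theta}(\xi_-^\beta-\xi_+^\beta)=2\sin(\pi\beta/2)\,q^{1+\beta}r^\beta .
\]
Hence
\[
T_\theta=\int_0^\infty\Big(\frac{\sin(\pi\beta/2)}\pi q^{1+\beta}r^\beta\frac{\omega\,g_2(\xi_+)}{m(\xi_+)m(\xi_-)}+\varrho(r)\Big)e^{-rqy}dr,
\]
where $\varrho$ is supported in $[0,0.62]$ and $|\varrho^{(j)}|\le(C_Y\kappa^2+C_\beta b)r^{\beta-j}$ for $j\le4$.

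We use the following elementary bound. If $|k^{(j)}|\le r^{\sigma-j}e^{-r/2}$ for $j\le J$, where $\sigma>0$ and $J\ge\sigma+2$, then
\[
\Big|\int_0^\infty ke^{-rz}dr\Big|\lesssim_J|z|^{-1-\sigma}\qquad(\Re z\ge0).
\]
To see this, split at $r=1/|z|$ and integrate by parts $J$ times on the outer piece.

Apply this bound to $\varrho$ with $\sigma=\beta$. Apply it with $\sigma=\beta+1$ to
\[
r^\beta\Big(\frac{\omega\,g_2(\xi_+)}{m(\xi_+)m(\xi_-)}-g_2(0)e^{-r}\Big).
\]
We obtain, in $\Pi_\theta$,
\[
T_\theta=\tau_\beta g_2(0)\Big(\frac q{1+qy}\Big)^{1+\beta}+O\big(\kappa|y|^{-2-\beta}\big)+O\big((C_Y\kappa^2+C_\beta b)|y|^{-1-\beta}\big).
\]
Since $|y|\ge Y/2$ and $g_2(0)=\int\fin+O(Y^{-4})$, this gives \eqref{tail}. \qed

\section{Proof of Lemma \ref{L5}}\label{AB}

For a smooth, symmetric, compactly supported $F(x,y)$, the integral
\[
\iint_{|x-y|>\ell}\frac{F(x,y)}{|x-y|^{1+\beta}}\,dxdy
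\]
is a multiple of $\ell^{-\beta}$, plus a constant, plus $o(1)$ as $\ell\to0$. We call the constant its finite part.

The finite part does not depend on the coordinate used for the cutoff. Indeed, for a smooth increasing change of variable $X$, the condition $|X(x)-X(y)|>\ell$ reads $|x-y|>\ell/X'(\frac{x+y}2)+O(\ell^3)$. This changes the integral by a multiple of $\ell^{-\beta}$ and by $O(\ell^{2-\beta})$.

By the Gagliardo formula for the $\dot H^{\beta/2}$ norm,
\[
\|\Db u\|_2^2=-C_\beta\,\mathrm{f.p.}\iint\frac{\Re(u(x)\bar u(y))}{|x-y|^{1+\beta}}dxdy .
\]
Let $u\in C_c^\infty(\R\setminus\{0\})$ be even. Differentiating this formula along the unitary flow generated by $\Lambda_\Omega=\Omega\partial_x+\frac12\Omega'$ gives
\[
2(|D|^\beta u,\Lambda_\Omega u)=-C_\beta\,\mathrm{f.p.}\iint k(x,y)\frac{\Re(u(x)\bar u(y))}{|x-y|^{1+\beta}}dxdy,
\]
where
\[
k(x,y)=(1+\beta)\frac{\Omega(x)-\Omega(y)}{x-y}-\frac{h(x)^\beta+h(y)^\beta}2 .
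\]
Let $\tau,\tau'$ correspond to $x,y>0$. By evenness, the right side equals
\[
-2C_\beta\,\mathrm{f.p.}\iint(K_++K_-)\Re\big(\tilde u(\tau)\overline{\tilde u(\tau')}\big)d\tau d\tau',\qquad
K_\pm=\frac{\sqrt{h(x)h(y)}\,k(x,\pm y)}{|x\mp y|^{1+\beta}} .
\]

Put $d=|\tau-\tau'|$. All $\tau$-derivatives of $\log h$ are bounded, since $\partial_\tau\log h=1-h^2$. Also $x-y=\int_{\tau'}^\tau h$ and $\Omega(x)-\Omega(y)=\int_{\tau'}^\tau h^{1+\beta}$. So for $d\le1$ the function $d^{1+\beta}K_+$ has bounded second derivatives. It is symmetric and equals $\beta$ on the diagonal. Hence
\[
K_+=\beta d^{-1-\beta}+O(d^{1-\beta})\qquad(d\le1).
\]

Next let $x<y$. Then
\[
|k(x,\pm y)|\lesssim h(y)^\beta,\qquad d\le\log\frac{h(y)}{h(x)}+y-x .
\]
Moreover $x+y\ge h(y)$ always, and $y-x\gtrsim h(y)$ if $d\ge1$. So $K_-$ everywhere, and $K_+$ for $d\ge1$, are bounded in modulus by
\[
C\Big(\frac{h(x)}{h(y)}\Big)^{1/2}\langle y-x\rangle^{-1-\beta}\lesssim\langle d\rangle^{-1-\beta}.
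\]
Thus $K_++K_--\beta d^{-1-\beta}$ is dominated by an integrable function of $\tau-\tau'$. By Young's inequality,
\begin{equation}\label{def}
2(|D|^\beta u,\Lambda_\Omega u)\ge2\beta\|\Db\tilde u\|_2^2-CM(u).
\end{equation}

Now let $u\in C_c^\infty(\R)$ be even, and apply \eqref{def} to $u-w_\ell$, where $w_\ell=\chi(|x|/\ell)u$. We have $u,\Lambda_\Omega u\in H^\beta$, and
\[
\|w_\ell\|_2\lesssim\ell^{1/2},\qquad\||D|^\beta w_\ell\|_2\lesssim\ell^{1/2-\beta},\qquad\|\Lambda_\Omega w_\ell\|_2\lesssim\ell^{1/2+\beta}.
\]
So the left side converges as $\ell\to0$, and \eqref{def} holds for $u$ by lower semicontinuity. Subtracting it from $2(|D|^\beta u,\Lambda u)=\beta\|\Db u\|_2^2$ proves the lemma for such $u$. Since $V$ and $V'$ are bounded, density in $H^2$ and lower semicontinuity give the general case. \qed

\end{document}
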